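\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OB}{\mathcal{O}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\bs}{\mathbin{\natural}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Push}{Push}
\DeclareMathOperator{\ind}{ind}

\title{Planar K\"ahler decomposition of 4--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every closed oriented smooth $4$--manifold is the union of two Stein fillings, one with reversed orientation, of a single planar contact $3$--manifold. In particular it is described by two positive factorizations of one framed pure braid. We also find the smallest page genus of such a decomposition for every spin$^c$ structure: it is zero if $c_1^2=\sigma$, and one otherwise. The main tool is a stable equivalence theorem for open books that uses only genus preserving Hopf plumbings.
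\end{abstract}

\maketitle

\section{Introduction}

A closed oriented $4$--manifold $X$ need not be complex or symplectic, but it can always be cut into two pieces that are. Akbulut and Matveyev \cite{AM} wrote $X=X_+\cup X_-$ with $X_+$ and $-X_-$ Stein. Building on work of Etnyre and Fuller \cite{EF}, Baykur \cite[Theorem 5.2]{Ba} arranged that the two pieces induce the same contact structure on their common boundary, and that they carry positive Lefschetz fibrations bounding the same open book. Thus $X$ is encoded by two positive factorizations of one mapping class of a surface $F$. The genus of $F$ is not controlled in this construction, since the open books are matched by appealing to Giroux's stabilization theorem.

The goal of this article is to show that $F$ can always be taken to have \emph{genus zero}. We also determine exactly what such a decomposition can carry. The two Stein structures combine to a spin$^c$ structure on $X$. We prove that a given spin$^c$ structure $\s$ comes from a decomposition of genus zero if and only if $c_1(\s)^2=\sigma(X)$, that every $X$ has such an $\s$, and that every spin$^c$ structure comes from a decomposition of genus one (Theorem~\ref{main}).

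Baykur's theorem has been extended to stably almost complex manifolds of all even dimensions by Breen \cite{Br}, and Lazarev \cite{La} has given a general method for matching the contact boundaries of Weinstein domains. Neither controls the pages, and to our knowledge no bound on the genus independent of $X$ was known. In dimension three, every manifold has a planar open book \cite{Ro}, every overtwisted contact structure is planar \cite{Et}, and every link lies on a planar page \cite{On}. To pass to dimension four one needs the corresponding uniqueness statement. Giroux and Goodman \cite{GG} classified open books up to arbitrary Hopf plumbings, but these raise the genus.

We prove the required uniqueness by Kirby calculus. In Section~\ref{cuts} we study $0$--surgery along a curve in a planar page. In Section~\ref{links} we use it to assign a planar open book to any framed link with a characteristic vector. The construction goes through pure plats, and its invariance is modeled on the Markov theorems of Birman \cite{Bi} and Mostovoy--Stanford \cite{MS}; pure plats were also used by Onaran \cite{On}. In Section~\ref{stable} we deduce that a planar open book on $\#_kS^1\times S^2$ with the appropriate spin$^c$ structure is stably trivial in genus zero when an integer index vanishes, and that a single torus summand absorbs this index. Section~\ref{decomposition} contains the decomposition theorem, and the last section gives consequences for folded K\"ahler structures.

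\section{Preliminaries}

Manifolds are smooth, compact, connected and oriented. We refer to \cite{GS} for Kirby calculus and Lefschetz fibrations, and to \cite{FM} for mapping class groups.

\subsection{Open book decompositions}
An \emph{open book} $\OB=(F,\phi)$ is a surface $F$ with nonempty boundary together with an element $\phi$ of the mapping class group $\Gamma(F)$ relative to $\partial F$, taken up to diffeomorphism. The right-handed Dehn twist along $\gamma$ is $t_\gamma$. Words for $\phi$ are read from left to right and may be permuted cyclically. One component of $\partial F$ is declared \emph{outer}, and the others are called \emph{holes}. We write $\OB\bs\OB'$ for the boundary sum along the outer components. Let $A$ be the annulus with trivial monodromy and $A^n$ its $n$--fold sum, so that $A^0$ is the disk. Let $T$ be the one-holed torus with monodromy $t_at_b$, where $a$ and $b$ meet once.

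A \emph{stabilization} attaches a $1$--handle to $F$ and multiplies $\phi$ by $t_\gamma^{\pm1}$, where $\gamma$ crosses the cocore once. Both signs are allowed. The twist may be inserted anywhere in a word for $\phi$, since conjugation by $\Gamma(F)$ preserves the condition on $\gamma$. We call the stabilization \emph{flat} if both feet of the handle lie on one boundary component, so that the genus is unchanged. If the outer component is split, either part may be declared outer; if it is merged with a hole, the result is outer. Conversely, suppose an arc joining two different boundary components is crossed once by one twist curve in a word and is missed by all other factors. Cutting along the arc and deleting that twist undoes a flat stabilization.

Let $\sim$ be the equivalence relation generated by flat stabilizations. We write $\OB\simeq\OB'$ if $\OB\bs A^m\sim\OB'\bs A^n$ for some $m,n$, and call $\OB$ \emph{stably trivial} if $\OB\simeq A^0$. Both relations are compatible with $\bs$.

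\begin{lemma}\label{diamond}
Two stabilizations of an open book, one of them flat, can be performed together, and each keeps its type when performed second. Consequently, if $\OB\sim\OB'$, then $\OB$ and $\OB'$ have a common iterated flat stabilization.
\end{lemma}

\begin{proof}
Slide the feet of the flat handle into a short interval that misses the other feet. Attach both handles and insert both twists. Each curve misses the cocore of the other handle, so either stabilization can be undone first. The second claim follows by induction.
\end{proof}

\subsection{Lefschetz fibrations and Stein manifolds}
A word $t_{\gamma_1}^{\epsilon_1}\cdots t_{\gamma_n}^{\epsilon_n}$, with $\epsilon_i=\pm1$, describes an \emph{achiral Lefschetz fibration} over the disk. Its total space is $F\times D^2$ with $2$--handles attached along the $\gamma_i$ in successive pages, with framings $-\epsilon_i$ relative to the page. It \emph{bounds} the open book whose monodromy is the given product. It is \emph{allowable} if every $\gamma_i$ is nonzero in $H_1(F)$, and it is a \emph{PALF} if in addition every $\epsilon_i$ is $1$.

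The oriented tangent planes to the fibers define a spin$^c$ structure away from the critical points, and this extends uniquely over them. Its relative Chern class on the $i$th handle is the rotation number of $\gamma_i$ with respect to a trivialization of $TF$; see \cite{Go} and \cite[Section 4]{EF}. Any stabilization of the boundary open book is realized by adding a canceling pair of handles to the fibration. This preserves the total space, the spin$^c$ structure and allowability.

We will use the following three results.

\begin{theorem}[\cite{LP,AO}, see also \cite{Ga,Pl,Gi}]\label{PALF}
The total space of a PALF has a Stein structure whose canonical spin$^c$ structure is that of the fibration, and whose boundary contact structure is supported by the boundary open book. Contact structures supported by the same open book are isotopic.
\end{theorem}

\begin{theorem}[Laudenbach--Po\'enaru \cite{LaP}]\label{extend}
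Every self-diffeomorphism of $\#_kS^1\times S^2$ extends over $\natural_kS^1\times B^3$.
\end{theorem}

\begin{theorem}[Etnyre \cite{Et}]\label{definite}
If a contact $3$--manifold is planar, that is, supported by an open book of genus zero, then every Stein filling of it has a nondegenerate negative definite intersection form.
\end{theorem}

\subsection{Planar open books and framed links}\label{marked}
A \emph{marked link} is an oriented framed link $L\subset S^3$ together with a spin$^c$ structure on its trace $X_L$. We record the latter by its Chern class, a homomorphism $r\colon H_2(X_L)\to\Z$ with $r(K)\equiv K\cdot K \pmod 2$ for every component $K$. Handle slides change the basis of $H_2(X_L)$ and leave $r$ alone. When a component is blown down, $r$ is restricted to its orthogonal complement.

Suppose $L$ is obtained from a Kirby diagram of a $2$--handlebody $X_1$ by replacing dots with zeros. Then $X_1$ is the result of surgery on the corresponding spheres in $X_L$. A marking that vanishes on the dotted circles therefore determines a spin$^c$ structure on $X_1$, and every spin$^c$ structure on $X_1$ arises in this way.

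Now let $F$ be planar, viewed as a disk $D$ with holes. Then $\Gamma(F)$ is the framed pure braid group, whose strands we orient upward and denote by the same letters as the holes. The twist $t_\gamma$ is a right-handed full twist of the strands inside $\gamma$, and it raises their framings by one. A fibration with fiber $F$ and monodromy $\beta$ has a Kirby diagram with one dotted circle for each hole and with the $\gamma_i$ in successive levels. Oriented counterclockwise, each essential $\gamma_i$ has rotation number one, so the spin$^c$ structure of an allowable fibration is given by $r(\gamma_i)=1$. Replace the dots with zeros and blow down the $\gamma_i$. Blowing down $\gamma_i$ replaces a strand $K$ inside it by $K+\epsilon_i\gamma_i$, which adds $\epsilon_i$ to both $K\cdot K$ and $r(K)$. We arrive at the closure $\widehat\beta$ with the marking
\[
r_\beta(K)=K\cdot K\qquad\text{for every strand }K .
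\]
In particular the $3$--manifold of $(F,\beta)$ is surgery on $\widehat\beta$.

A marked link is \emph{admissible} if surgery on it gives $\#_kS^1\times S^2$ for some $k\ge0$ and $r$ vanishes on the radical of the intersection form. Then $r$ is a characteristic vector of the unimodular quotient, and the \emph{index}
\[
\ind(L,r)=\tfrac18\bigl(r^2-\sigma(X_L)\bigr)
\]
is an integer. We apply these terms to $(F,\beta)$ through $(\widehat\beta,r_\beta)$. The index is additive under $\bs$.

\section{Cutting planar open books}\label{cuts}

In this section $F$ is a disk $D$ with holes. By a \emph{disk in $F$} we mean a closed disk $x$ in the interior of $D$ with $\partial x\subset F$. A hole counts as a disk, and $t_x$ is the twist along $\partial x$. If disjoint disks $x$ and $y$ are joined by an arc in $F$, we write $x+y$ for a regular neighborhood of the union, and put
\[
P(x,y)=t_{x+y}\,t_x^{-1}t_y^{-1}.
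\]
This is the braid in which $x$ travels once around $y$. Three disks form an \emph{empty triangle} if they are joined in pairs by arcs that enclose no hole. The lantern relation then reads
\begin{equation}\label{lantern}
P(x,y+z)=P(x,y)P(x,z)\quad\text{or}\quad P(x,y+z)=P(x,z)P(x,y),
\end{equation}
where the order depends only on the orientation of the triangle, and reverses with it.

Let $\Push(x)$ be the group of mapping classes supported outside $x$ that become trivial when the holes in $x$ are filled. By the Birman exact sequence it is generated by $t_x$ and the $P(x,b)$, where $b$ runs over the holes outside $x$, joined to $x$ by any fixed system of disjoint arcs.

A \emph{tether} of a hole is an arc from it to the outer boundary. To \emph{add a hole} is to attach a $1$--handle with adjacent feet to the outer boundary. The cocore is then a tether of the new hole.

\begin{definition}
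Let $x$ be a disk in $F$ and $\alpha$ an arc from the outer boundary to $x$. Add a hole $e$ at the end of $\alpha$. The \emph{cut along $x$} is $[x]=P(x,e)$.
\end{definition}

In the closed braid, the strand $e$ is a $0$--framed copy of $\partial x$. We consider words whose letters are cuts and elements of $\Gamma(F)$, where each cut has its own new hole. Such a word describes a planar open book. We write $U\approx V$ if replacing $U$ by $V$ in any word preserves the $\sim$ class. When we work with one cut, we regard the holes of all the others as part of $F$.

\begin{lemma}\label{absorb}
We have $h[x]\approx[x]\approx[x]h$ for every $h\in\Push(x)$. Up to $\approx$, the cut does not depend on $\alpha$.
\end{lemma}

\begin{proof}
It suffices to prove the first claim for generators. We begin with $t_x$, which commutes with $[x]$. Attach a $1$--handle to the hole of the cut, splitting it into adjacent holes $e$ and $e'$ that form an empty triangle with $x$. The cut becomes $P(x,e+e')$. Complete the stabilization by inserting $t_{x+e'}^{-1}$ next to it. If we insert on the appropriate side, \eqref{lantern} turns the product into
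\[
P(x,e)\,t_x^{-1}t_{e'}^{-1}.
\]
Destabilizing along the tether of $e'$ gives $[x]\approx[x]t_x^{-1}$.

Next let $b$ be a hole joined to $x$ by an arc disjoint from $\alpha$. Join $e$ to $b$ by an arc running parallel to $\alpha$ and then to this arc. It can pass $x$ on either side, giving empty triangles of both orientations. Hence each of $P(x,e)P(x,b)$ and $P(x,b)P(x,e)$ has the form $P(x,e+b)$, and it is enough to show that $P(x,e+b)\approx P(x,e)$.

Let $g$ be either $e$ or $e+b$. Add a hole $e'$ next to $e$, joined to $x$ by a parallel of $\alpha$ on the side away from the triangle. Then $x,g,e'$ form an empty triangle. Applying \eqref{lantern} to $P(g,x+e')$ gives
\[
P(x,g)\,t_{g+e'}=t_{x+g+e'}\,t_{x+e'}^{-1}\,t_{e'},
\]
possibly with the two factors on the left exchanged. The left side is a flat stabilization of $P(x,g)$. On the right side the tether of $e$ is crossed only by $\partial(x+g+e')$, and only once. Destabilizing along it leaves $t_{x+e'}^{-1}t_{e'}$, which is the same for both choices of $g$.

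Finally, let $\alpha'$ be another arc. Sliding its endpoint along the outer boundary does not change the open book, so we may assume that it starts where $\alpha$ does. The sets $x\cup\alpha$ and $x\cup\alpha'$ become isotopic when the holes in $x$ are filled. Thus $\alpha'=h(\alpha)$ for some $h\in\Push(x)$. The two cuts are conjugate by $h$, and the first claim applies.
\end{proof}

Since $\alpha$ can be chosen to avoid any disk disjoint from $x$, the cut $[x]$ commutes up to $\approx$ with cuts along such disks and with mapping classes supported in them.

\begin{lemma}\label{erase}
The following operations preserve the $\sim$ class of a word.
\begin{enumerate}
\item[(a)] Filling a hole $j$ and deleting a cut $[x]$, when $j$ has a tether that crosses $\partial x$ once and is missed by the rest of the word.
\item[(b)] Replacing $[x][x]$ by $[x]$ and adding a summand $A$.
\item[(c)] Filling a hole $j$ and deleting a cut $[j]$ along that hole.
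\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose $\alpha$ to miss the tether, and replace $[x]$ by $[x]t_x=t_{x+e}t_e^{-1}$. Destabilize along the tether of $j$, and then along that of $e$.

(b) The second cut is an element of $\Push(x)$ on the page that includes its hole. The first cut absorbs it, and this leaves a hole whose tether is missed by the whole word.

(c) The rest of the word differs by an element of $\Push(j)$ from a mapping class supported away from a tether of $j$. Apply Lemma~\ref{absorb} and (a).
\end{proof}

\section{Planar open books from framed links}\label{links}

Let $(L,r)$ be a marked link in $D\times(0,1)$ on which the height is a Morse function. The critical points divide $L$ into monotone \emph{segments}. For each component choose an embedded polygon in $D$ whose vertices, in counterclockwise order, correspond to its segments in their order along the component. The edges then correspond to the critical points. Bigons are allowed, and the polygons must bound disjoint disks. Let $F$ be $D$ with a hole at every vertex, and let $\Delta_p$ be a thin disk around the edge corresponding to the critical point $p$. The disks of the minima are pairwise disjoint, as are those of the maxima.

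Pull each minimum $p$ down to its edge in $D\times0$ inside a \emph{tube}: a solid cylinder that runs from $\Delta_p\times0$ to $p$, meets each intermediate level in a disk, and contains only the two strands being pulled. Pull the maxima up to $D\times1$ in the same way, using disjoint tubes. This exhibits $L$ as the plat closure of a pure braid with one strand for each segment. Give the strands framings, so as to obtain $\beta\in\Gamma(F)$. For a component $K$ of $L$ put
\[
\kappa_K=\sum_{s\subset K}\epsilon_s\,s\ \in H_2(X_{\widehat\beta}),
\]
where $\epsilon_s=1$ if $K$ ascends along the segment $s$, and $\epsilon_s=-1$ otherwise.

\begin{definition}
The framed braid $\beta$ is a \emph{model} of $(L,r)$ if
\begin{equation}\label{modeleq}
\kappa_K\cdot\kappa_K=K\cdot K\quad\text{and}\quad r_\beta(\kappa_K)=r(K)
\end{equation}
for every $K$. We then let $\Phi(L,r)$ be the open book of the word
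\[
\beta\,\prod_{p\text{ maximum}}[\Delta_p]\ \prod_{p\text{ minimum}}[\Delta_p].
\]
\end{definition}

The two left-hand sides in \eqref{modeleq} have the same parity, and raising the framing of $s$ changes them by $1$ and $\epsilon_s$. Hence models exist for every choice of polygons and tubes.

\begin{proposition}\label{isotopy}
The $\sim$ class of $\Phi(L,r)$ depends only on the isotopy class of the marked link.
\end{proposition}

\begin{proof}
\emph{Step 1: framings.} Two models with the same unframed braid differ by a product of elements $(t_st_{s''}^{-1})^{\pm1}$, where $s,s',s''$ are consecutive segments of a component with at least four segments. Let $\Delta$ and $\Delta'$ be the disks of the edges $ss'$ and $s's''$. One belongs to a maximum and the other to a minimum. Put $y=\Delta+s''=s+\Delta'$. Then
\[
t_yt_{s''}^{-1}=P(\Delta,s'')t_\Delta\in\Push(\Delta),\qquad
t_yt_s^{-1}=P(\Delta',s)t_{\Delta'}\in\Push(\Delta').
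\]
These two elements commute, and their ratio is the central element $t_st_{s''}^{-1}$. Write this ratio between the two groups of cuts, with each factor next to its own cut. Lemma~\ref{absorb} removes both factors.

\emph{Step 2: tubes.} Tubes are neighborhoods of monotone arcs. By general position, any two systems of tubes are connected by isotopies and by changing one tube at a time. Suppose we change the tube of a minimum $p$. The two braids agree above $p$, and below $p$ they differ only in the motion of the disk $\Delta_p$. So, for suitable framings, $\beta$ is replaced by $h\beta$ with $h\in\Push(\Delta_p)$. As $\Delta_p$ contains one ascending and one descending segment of the same component, the generators of $\Push(\Delta_p)$ preserve \eqref{modeleq}. The cut $[\Delta_p]$ absorbs $h$, and Step 1 takes care of the framings. Maxima are treated in the same way.

\emph{Step 3: polygons and Morse isotopies.} Any two systems of polygons are related by an isotopy of $D$. Running this isotopy near the bottom, and its reverse near the top, converts a model for one system into a model for the other. The open book changes by a diffeomorphism. So the class of $\Phi(L,r)$ is well defined for a given Morse link. A model of $L$ is also a model of every nearby link, so the class is constant along isotopies through Morse links.

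\emph{Step 4: births.} A generic isotopy fails to be Morse only at finitely many births and deaths of a small zigzag on one segment. Let $L'$ be obtained from $L$ by a birth. Through Morse links we can slide the zigzag up to the maximum $p$ at the end of its segment. Then $L'$ is $L$ with a dimple at $p$.

Fix a model $\beta$ of $L$, and let $a,d$ be the ends of the edge of $p$. Choose an arc from the outside of this edge to $\partial D$ that misses the other edges, and add two holes $u,v$ at its end. Replace the edge $ad$ by a path $auvd$ running along the arc, so that it encloses an empty quadrilateral with the old edge. Extend $\beta$ by the identity. The result is a model of $L'$, with maxima at $au$ and $vd$ and a new minimum at $uv$. We must show that the subword $[au][vd][uv]$ can be replaced by $[ad]$ while filling $u$ and $v$. Here cuts are named by their edges.

Put $Z=[vd][uv]$. Let $e$ be the hole of the cut $[au]$. Choose its arc to reach the old edge $ad$ from inside the polygon, and prolong it to a fan of arcs from $e$ to $a,u,v,d$. The triangles $eau$, $euv$, $evd$ and $ead$ are empty and have the same orientation. Write $P_j=P(e,j)$. By \eqref{lantern}, either
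\[
[au]=P_aP_u,\quad P_uP_v\in\Push(\Delta_{uv}),\quad P_vP_d\in\Push(\Delta_{vd}),\quad [ad]=P_aP_d,
\]
or the same holds with all four products reversed. In these two cases we use, respectively,
\[
P_u^{-1}=(P_vP_d)\,P_d^{-1}\,(P_uP_v)^{-1},\qquad P_u=(P_dP_v)^{-1}\,P_d\,(P_vP_u).
\]
Lemma~\ref{absorb} gives $[vd]P_u^{\eta}[uv]\approx[vd]P_d^{\eta}[uv]$, with $\eta=-1$ or $\eta=1$. Since $P_u$ commutes with $[vd]$ and $P_d$ commutes with $[uv]$, we get $P_uZ\approx ZP_d$ in both cases. Also $P_a$ commutes with $Z$, so
\[
[au]\,Z\approx Z\,[ad].
\]
Now the tether of $u$ meets only the cut $[uv]$. Lemma~\ref{erase}(a) removes $u$ and $[uv]$, and then it removes $v$ and $[vd]$.
\end{proof}

\begin{proposition}\label{moves}
{\rm(a)} For a planar open book $(F,\beta)$ we have $\Phi(\widehat\beta,r_\beta)\simeq(F,\beta)$.

{\rm(b)} The $\simeq$ class of $\Phi(L,r)$ is unchanged by blowing down a $\pm1$--framed unknotted component $U$ with $r(U)=\pm1$.

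{\rm(c)} The $\simeq$ class of $\Phi(L,r)$ is unchanged by handle slides.
\end{proposition}

\begin{proof}
(a) Choose disjoint tethers for the holes of $F$, and add a hole at the end of each. Use vertical $0$--framed strands at the new holes as the closing arcs of $\widehat\beta$. Then $\beta$, extended by the identity, is a model whose polygons are bigons along the tethers. The two cuts of each bigon are along the same disk. By Lemma~\ref{erase}(b) and (a) we can delete them and fill the new hole, at the cost of a summand $A$.

(b) Let $\epsilon$ be the framing of $U$. For a component with two segments the same word serves for either orientation, so we may orient $U$ to have $r(U)=\epsilon$. Isotope the link so that $U$ is the boundary of a horizontal disk $x$, running counterclockwise if $\epsilon=1$ and clockwise if $\epsilon=-1$. Choose a model of $L\setminus U$ whose tubes miss $x$, and factor it as $\beta_1\beta_2$ at the level of $x$. Add adjacent holes $e$ and $e'$, and join $e$ to $x$ by an arc. Then
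\[
\beta_1\,P(x,e)^\epsilon\,t_e^\epsilon\,\beta_2=\beta_1\,t_{x+e}^\epsilon\,t_x^{-\epsilon}\,\beta_2
\]
is a model of $(L,r)$, in which $U$ has ascending segment $e$ and vertical descending segment $e'$. As in (a), remove $e'$ and the two cuts of $U$. Destabilizing along the tether of $e$ leaves $\beta_1t_x^{-\epsilon}\beta_2$, followed by the cuts of $L\setminus U$.

This is a model of the blown-down link. Indeed, let $n$ be the algebraic number of upward passages of a component $K$ through $x$, so that $K\cdot U=\epsilon n$. Blowing down replaces $K$ by $K-nU$, which changes $K\cdot K$ by $-\epsilon n^2$ and $r(K)$ by $-\epsilon n$. The twist $t_x^{-\epsilon}$ has the same effect on the left-hand sides of \eqref{modeleq}.

(c) We follow Fenn and Rourke \cite{FR}, keeping track of $r$. Suppose $K_1$ slides over $K_2$. Blow up away from the band, with $r=\pm1$ on each new circle, to change crossings of $K_2$ until it is unknotted. Blowing up a meridian changes the pair $(K_2\cdot K_2,\,r(K_2))$ by any one of $(\pm1,\pm1)$ that we choose. So we can arrange that this pair is $(1,1)$. The links before and after the slide now have the same marked blow-down along $K_2$, and (b) applies. Finally, blow down the auxiliary circles. This gives the slide of the original link.
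\end{proof}

\section{Stable equivalence in genus zero and one}\label{stable}

\begin{theorem}\label{zero}
An admissible planar open book of index zero is stably trivial.
\end{theorem}

\begin{proof}
Let the open book be $(F,\beta)$. We simplify $(\widehat\beta,r_\beta)$ by the moves of Proposition~\ref{moves}, all of which preserve admissibility and the index. By Kirby's theorem \cite{Ki}, after adding split $\pm1$--framed unknots, which we mark with $r=1$, the link can be slid to a split union of $0$--framed unknots and $\pm1$--framed unknots $U_i$. The former span the radical, so $r$ vanishes on them. The numbers $r(U_i)$ are arbitrary odd integers, and we adjust them by handle slides of the kind used by Wall \cite{Wa}.

Add two more split unknots, with framings $1$ and $-1$ and with $r=1$. Sliding the second over the first gives a split Hopf link $G\cup J$ with
\[
G\cdot G=0,\qquad G\cdot J=1,\qquad r(G)=2 .
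\]
Sliding $U_i$ over $G$ makes it a meridian of $J$ and changes $r(U_i)$ by $\pm2$, with either sign available. Sliding $J$ over $U_i$ splits $U_i$ off again. This changes $J\cdot J$ by one and preserves the three displayed equations. By repeating this we make every $r(U_i)$ equal to $1$, and we blow down the $U_i$. If $J\cdot J$ is now even, add an unknot with $r=-1$ and treat it in the same way, which makes $J\cdot J$ odd. Then slide $J$ over $G$ until $J\cdot J=1$.

The Hopf link has signature zero and $r^2=4r(J)-4$. Since the index is zero, $r(J)=1$. So we may blow down $J$, and then $G-J$, which has framing $-1$ and $r=1$. What remains is the closure of a trivial braid with zero framings and $r=0$. By Proposition~\ref{moves}(a), $(F,\beta)\simeq A^k\simeq A^0$.
\end{proof}

To treat the other indices we allow one stabilization that raises the genus.

\begin{lemma}\label{raise}
If $\OB$ is planar and stably trivial, and $S$ is a stabilization of $\OB$ that is not flat, then $S\simeq T$.
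\end{lemma}

\begin{proof}
The $\sim$ class of a non-flat stabilization depends only on the pair of boundary components that it joins. Indeed, two stabilizations joining the same pair can be performed together, and each is flat when performed second.

By Lemma~\ref{diamond} we may assume that $\OB$ is obtained from $A^n$ by $k$ flat stabilizations, and we induct on $k$. If $k=0$, we can take the monodromy of $S$ to be a positive twist along a nonseparating curve $b$. A flat stabilization along a curve meeting $b$ once turns $S$ into $T\bs A^n$.

Let $k>0$, and let $\OB$ be obtained from $\OB'$ by the last handle $h$. Let $h'$ be the handle of $S$. Suppose first that the pair joined by $h'$ is not the pair of components along the two sides of $h$. Choose the curve of $h'$ to miss the cocore of $h$. Then $S$ is a flat stabilization of a non-flat stabilization of $\OB'$, and the inductive hypothesis applies.

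Otherwise we may interlace $h$ and $h'$ along a short boundary interval of $\OB'$, so that they form a one-holed torus summand, and choose the curve of $h'$ to be its core in that summand. Now regard $h$ as attached last. It is then the non-flat handle, so we may replace its curve by its core as well, and take both twists positive. Thus $S$ is equivalent to the boundary sum of $\OB'$ and $T$ along some boundary component. Undoing the remaining flat stabilizations leaves the sum of $A^n$ and $T$ along some boundary component. Whichever component this is, the result is $T\bs A^n$.
\end{proof}

\begin{theorem}\label{one}
For every admissible planar open book $\OB$ we have $T\bs\OB\simeq T$.
\end{theorem}

\begin{proof}
Let $\Sigma$ be the torus with two boundary components $\delta_1,\delta_2$, where $\delta_2$ is outer. Let $a,b,c$ be the standard chain of curves on $\Sigma$, and use the same letters for the twists along them. The chain relation gives
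\[
t_{\delta_1}t_{\delta_2}=(abc)^4=a^2c^2(bacb)^2 .
\]
Put $w=ba^2c^3$. Writing $\doteq$ for conjugacy and using the braid relations, we find
\begin{align*}
w^{-1}t_{\delta_1}t_{\delta_2}&=c^{-1}(bacb)^2b^{-1}\doteq bacb^2a\doteq abacb^2=babcb^2\\
&=bac^2bc\doteq ac^2bcb=ac^3bc\doteq ac^4b .
\end{align*}
Therefore
\[
S=\bigl(\Sigma,\ ba^2c^3\,t_{\delta_2}^{-1}\bigr)\ \cong\ \bigl(\Sigma,\ b^{-1}c^{-4}a^{-1}\,t_{\delta_1}\bigr).
\]
For $i=1,2$ there is an arc from $\delta_i$ to itself that crosses $b$ once and misses $a$ and $c$. Cutting along it gives a pair of pants, bounded by copies of $a$, $c$ and the other $\delta_j$. Hence $S$ is a non-flat stabilization of two open books on the pair of pants:
\begin{itemize}
\item $\OB_+$, with $-1$ twist on the outer boundary and $2$, $3$ twists on the holes;
\item $\OB_0$, with $-1$ twist on the outer boundary and $-4$, $1$ twists on the holes.
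\end{itemize}
Their closed braids are Hopf links, with linking matrices
\[
\begin{pmatrix}1&-1\\-1&2\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}-5&-1\\-1&0\end{pmatrix}.
\]
Both give $S^3$. The first has $r^2=10$ and $\sigma=2$, so $\ind\OB_+=1$. The second has $r^2=\sigma=0$, so $\ind\OB_0=0$. Let $\OB_-$ be $\OB_+$ with the inverse monodromy, which has index $-1$.

By Theorem~\ref{zero}, $\OB_0$ and $\OB_+\bs\OB_-$ are stably trivial. Lemma~\ref{raise} now gives $S\simeq T$ and $S\bs\OB_-\simeq T$. It follows that $T\bs\OB_-\simeq T$, and then that $T\bs\OB_+\simeq T\bs\OB_-\bs\OB_+\simeq T$. So we can add copies of $\OB_\pm$ to $T\bs\OB$ without changing its class, until the planar summand has index zero. Theorem~\ref{zero} completes the proof.
\end{proof}

\section{Decomposition theorem}\label{decomposition}

We first need a planar version of Harer's theorem \cite{Ha} on $2$--handlebodies.

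\begin{lemma}\label{handlebody}
Let $X_1$ be a $2$--handlebody with a spin$^c$ structure $\s$.
\begin{enumerate}
\item[(a)] $X_1$ has a Kirby diagram that is the closure of a framed pure braid $\beta\in\Gamma(F)$, in which the dotted strands form a trivial braid and $r_\beta$ represents $\s$.
\item[(b)] $X_1$ has an allowable achiral Lefschetz fibration with planar fibers and spin$^c$ structure $\s$, which bounds an open book $\sim(F,\beta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Start with any diagram and a marking that represents $\s$. Draw the dotted circles as the closure of vertical strands in $D\times[0,1]$, with the attaching link of the $2$--handles in $D\times(0,1)$. Choose a model of this link, with polygons and tubes that avoid the vertical strands. Form its word, but omit one cut for each component. Put a dot on the strand of each remaining cut, and let $\beta$ be the resulting braid. The dotted strands form a trivial braid, since each of them moves only around undotted ones.

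The dotted strand of $[\Delta_p]$ is a small circle around the two segments that meet at $p$. For each component $K$, these circles join the segments of $K$ in a path, so they cancel all but one of the corresponding $2$--handles. Each cancellation replaces two parallel strands by a cap and a cup. On the side of the model these caps and cups reassemble $K$. Between the two groups of cuts they form an unknot, which lies over the polygon of $K$ and is split from everything else. The omitted cut joins this unknot to $K$ by a connected sum. The surviving $2$--handle is therefore attached along $K$ and represents $\kappa_K$. By \eqref{modeleq} it has the original framing and marking.

(b) Let $K_j$ be the undotted strands of $\beta$. Add holes $\mu_j$, joined to the $K_j$ by disjoint arcs, and let $\OB_0$ be the open book with monodromy
\[
\beta_0=\beta\prod_jt_{K_j}[K_j]=\beta\prod_jt_{K_j+\mu_j}t_{\mu_j}^{-1}.
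\]
By Lemma~\ref{erase}(c) we can fill all the $K_j$. This leaves the dotted strands, so $\OB_0\sim A^n$ for some $n$. By Lemma~\ref{diamond}, an iterated flat stabilization of $\OB_0$ bounds an allowable fibration on $V=\natural_nS^1\times B^3$. Attach positive Lefschetz handles to $V$ along the curves $m_j=\partial\mu_j$, and let $W$ be the cobordism that they form. The new boundary open book is an iterated flat stabilization of the one with monodromy $\beta\prod t_{K_j+\mu_j}$. The latter destabilizes to $(F,\beta)$.

We now identify $V\cup W$. The manifold $\partial V$ is surgery on $\widehat\beta_0$. This link is $\widehat\beta$ with the framing of each $K_j$ raised by one and with a $0$--framed meridian $\mu_j$ of $K_j$ added. The curve $m_j$ is a $(-1)$--framed meridian of $\mu_j$. Slide $m_j$ over $K_j$ to obtain $K_j-m_j$, and erase the pair $K_j,\mu_j$. This identifies $\partial V$ with the boundary of the $1$--handlebody of $X_1$, and carries the $m_j$ to the $K_j$ with their original framings. By Theorem~\ref{extend}, $V\cup W\cong X_1$.

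Since $H^1(V)\to H^1(\partial V)$ is onto, a spin$^c$ structure on $X_1$ is determined by its restriction to $W$. For the fibration, this restriction depends only on the open book on $\partial V$ and the curves $m_j$, and it is unaffected by stabilizations. So we may compute it using any allowable fibration that bounds $\OB_0$. By Section~\ref{marked}, it extends over the trace of $\widehat\beta_0\cup\bigcup m_j$ as the marking that is $r_{\beta_0}$ on the strands and $1$ on each $m_j$. This marking vanishes on the $\mu_j$ and on the dotted strands, so it descends to $X_1$. Its value on $K_j-m_j$ is $r_{\beta_0}(K_j)-1=r_\beta(K_j)$. Hence it represents $\s$.
\end{proof}

\begin{definition}
A \emph{Stein decomposition} of a closed $4$--manifold $X$ is a splitting $X=X_+\cup X_-$, together with Stein structures on $X_+$ and $-X_-$ that induce isotopic contact structures on $H=\partial X_+=-\partial X_-$. It \emph{induces} $\s$ if $\s$ restricts to the canonical spin$^c$ structure on both pieces. Here spin$^c$ structures on $X_-$ and $-X_-$ are identified as usual. It \emph{has genus $g$} if $X_+$ and $-X_-$ admit PALFs with fibers of genus $g$ that bound the same open book on $H$, and this open book supports the contact structure.
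\end{definition}

\begin{theorem}\label{main}
Let $X$ be a closed oriented smooth $4$--manifold.
\begin{enumerate}
\item $X$ has a Stein decomposition of genus zero.
\item A spin$^c$ structure $\s$ on $X$ is induced by a Stein decomposition of genus zero if and only if $c_1(\s)^2=\sigma(X)$.
\item Every spin$^c$ structure on $X$ is induced by a Stein decomposition of genus one.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $\s$. Let $X_1$ be the union of the handles of index at most two in a handle decomposition of $X$ with one $0$--handle and one $4$--handle. The rest is $X_2\cong\natural_kS^1\times B^3$. Apply Lemma~\ref{handlebody} to $X_1$, and put $\OB=(F,\beta)$.

The manifold $X'=X_{\widehat\beta}\cup X_2$ is obtained from $X$ by surgery on circles. The trace of these surgeries is a spin$^c$ bordism from $\s$ to a structure on $X'$ that extends $r_\beta$. Moreover $H_2(X')$ is the quotient of $H_2(X_{\widehat\beta})$ by its radical. Thus $\OB$ is admissible, and
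\[
8\ind\OB=c_1(\s)^2-\sigma(X).
\]

Suppose that this number is zero. By Theorem~\ref{zero}, $\OB\bs A^m\sim A^n$ for some $m$ and $n$. The open book $A$ bounds $S^1\times B^3$ with no critical points. It also bounds $S^2\times D^2$, through the allowable word $t_\gamma t_\gamma^{-1}$, where $\gamma$ is the core. By Lemmas~\ref{handlebody} and~\ref{diamond}, the manifolds
\[
X_1'=X_1\bs\bigl(\natural_mS^2\times D^2\bigr)\qquad\text{and}\qquad V=\natural_nS^1\times B^3
\]
have allowable achiral Lefschetz fibrations of genus zero that bound the same open book. For an arbitrary index, we first sum the fibration on $X_1$ with the PALF on $B^4$ that bounds $T$. Theorem~\ref{one} gives $T\bs\OB\bs A^m\sim T\bs A^n$, and we reach the same conclusion with fibers of genus one.

In either case, glue $X_1'$ to $-V$ by matching the open books. The summands $S^2\times D^2$ come from adding $m$ canceling pairs of $2$-- and $3$--handles to $X$. So by Theorem~\ref{extend} the union is $X$, by a diffeomorphism that is the identity on $X_1$.

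The next step is the one used in \cite{Ba}. Let $F'$ be the common fiber. The two fibrations combine to an achiral Lefschetz fibration $f\colon E\to S^2$, and $X=E\cup(\partial F'\times B^3)$. Choose a circle in $S^2$ that separates the positive critical values from the negative ones, and a disk in $B^3$ that it bounds. This splits $X$ into a PALF $X_+$ and a piece $X_-$ with only negative critical points. Reversing the orientation of the base makes $-X_-$ a PALF, and the two PALFs bound the same open book. By Theorem~\ref{PALF} we have a Stein decomposition, of genus zero or one respectively.

Away from the critical points, $TE\oplus\R\cong\ker df\oplus\R^3$, and this defines a spin$^c$ structure on $E$. It extends over $X$, because $\ker df$ is trivial along $\partial F'\times S^2$. Over any disk in $S^2$, with either orientation, it is the spin$^c$ structure of the restricted fibration. So it is canonical on $X_+$ and $-X_-$, and it agrees with $\s$ on $X_1$. As $H^2(X)\to H^2(X_1)$ is injective, it equals $\s$. This proves (3) and the existence statement in (2).

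Conversely, suppose that $\s$ is induced by a Stein decomposition whose contact structure $\xi$ is planar. Let $M$ be $X_+$ or $-X_-$. By Theorem~\ref{definite}, $\sigma(M)=-b_2(M)$, the map $H^2(M;\Q)\to H^2(H;\Q)$ vanishes, and $b_1(M)=b_1(H)$. Hence $c_1(\xi)$ is torsion, and Gompf's invariant \cite{Go} of the plane field $\xi$ is
\[
\theta(\xi)=c_1(M)^2-2\chi(M)-3\sigma(M)=c_1(M)^2-\sigma(M)-2+2b_1(H).
\]
Thus $c_1^2-\sigma$ takes the same value on $X_+$ and on $-X_-$. The difference of these two values is $c_1(\s)^2-\sigma(X)$, which is therefore zero.

For (1) it remains to find $\s$ with $c_1(\s)^2=\sigma(X)$. Every characteristic vector of the intersection form is the image of some $c_1(\s)$. By Donaldson's theorem \cite{Do} and the classification of indefinite unimodular forms, the form is either diagonal, or even with a hyperbolic summand. In the first case take the sum of a diagonalizing basis. In the second take the vector $2\,(1,\sigma(X)/8)$ in the hyperbolic summand.
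\end{proof}

\section{Folded K\"ahler structures}

The folding construction in the proof of \cite[Theorem 6.2]{Ba} applies to any Stein decomposition. In the terminology of that paper, Theorem~\ref{main} gives the following.

\begin{corollary}
Every closed oriented $4$--manifold has a nicely folded K\"ahler structure whose fold is a planar contact manifold, with a compatible folded Lefschetz fibration of genus zero.
\end{corollary}

Replacing each $S^1\times B^3$ in $X=E\cup(\partial F'\times B^3)$ by $D^2\times S^2$ caps off the fibers. This gives a genus zero version of the main theorem of \cite{EF}, with several circles in place of one.

\begin{corollary}
Every closed oriented $4$--manifold is obtained from an achiral Lefschetz fibration of genus zero over $S^2$ by surgery on disjoint sections of square zero.
\end{corollary}

Planarity also fixes the Betti numbers of the pieces. The next statement follows from Theorem~\ref{definite} and the Mayer--Vietoris sequence.

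\begin{corollary}
In a Stein decomposition of genus zero, $X_+$ is negative definite and $X_-$ is positive definite, with
\[
b_2(X_+)=b_2^-(X),\qquad b_2(X_-)=b_2^+(X),\qquad b_1(X_\pm)=b_1(H)=b_1(X).
\]
In particular, every rational homology $4$--sphere is the union of two Stein rational homology balls, one with reversed orientation, that fill the same planar contact manifold.
\end{corollary}

\begin{example}
The manifold $\overline{\mathbb{CP}}{}^2$ is the union of the disk bundle of Euler number $-4$ over $S^2$ and the reversed disk cotangent bundle of $\mathbb{RP}^2$. These pieces are the PALFs given by the two sides of the lantern relation, and the fold is $L(4,1)$.

Torsion in the homology of the fold cannot be avoided here. If $H$ were an integral homology sphere, $X_+$ would contain a class of square $-1$. Filling the holes embeds a planar PALF with $n$ vanishing cycles in $B^4\#_n\overline{\mathbb{CP}}{}^2$, and identifies its second homology with the kernel of $\Z^n\to H_1(F)$. A class of square $-1$ would therefore give a null-homologous vanishing cycle, contrary to allowability.
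\end{example}

\begin{thebibliography}{99}

\bibitem{AM} S. Akbulut, R. Matveyev, \emph{A convex decomposition theorem for 4--manifolds}, Int. Math. Res. Not. (1998), no. 7, 371--381.

\bibitem{AO} S. Akbulut, B. Ozbagci, \emph{Lefschetz fibrations on compact Stein surfaces}, Geom. Topol. 5 (2001), 319--334.

\bibitem{Ba} R. \.I. Baykur, \emph{K\"ahler decomposition of 4--manifolds}, Algebr. Geom. Topol. 6 (2006), 1239--1265.

\bibitem{Bi} J. S. Birman, \emph{On the stable equivalence of plat representations of knots and links}, Canad. J. Math. 28 (1976), 264--290.

\bibitem{Br} J. Breen, \emph{Folded symplectic forms in contact topology}, arXiv:2311.16058.

\bibitem{Do} S. K. Donaldson, \emph{The orientation of Yang--Mills moduli spaces and 4--manifold topology}, J. Differential Geom. 26 (1987), 397--428.

\bibitem{Et} J. B. Etnyre, \emph{Planar open book decompositions and contact structures}, Int. Math. Res. Not. (2004), no. 79, 4255--4267.

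\bibitem{EF} J. B. Etnyre, T. Fuller, \emph{Realizing 4--manifolds as achiral Lefschetz fibrations}, Int. Math. Res. Not. (2006); arXiv:math/0510008.

\bibitem{FM} B. Farb, D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{FR} R. Fenn, C. Rourke, \emph{On Kirby's calculus of links}, Topology 18 (1979), 1--15.

\bibitem{Ga} D. T. Gay, \emph{Explicit concave fillings of contact three-manifolds}, Math. Proc. Cambridge Philos. Soc. 133 (2002), 431--441.

\bibitem{Gi} E. Giroux, \emph{G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures}, Proc. ICM (Beijing, 2002), Vol. II, 405--414.

\bibitem{GG} E. Giroux, N. Goodman, \emph{On the stable equivalence of open books in three-manifolds}, Geom. Topol. 10 (2006), 97--114.

\bibitem{Go} R. E. Gompf, \emph{Handlebody construction of Stein surfaces}, Ann. of Math. 148 (1998), 619--693.

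\bibitem{GS} R. E. Gompf, A. I. Stipsicz, \emph{4--manifolds and Kirby calculus}, Amer. Math. Soc., 1999.

\bibitem{Ha} J. Harer, \emph{Pencils of curves on 4--manifolds}, PhD thesis, University of California, Berkeley, 1979.

\bibitem{Ki} R. Kirby, \emph{A calculus for framed links in $S^3$}, Invent. Math. 45 (1978), 35--56.

\bibitem{LaP} F. Laudenbach, V. Po\'enaru, \emph{A note on 4--dimensional handlebodies}, Bull. Soc. Math. France 100 (1972), 337--344.

\bibitem{La} O. Lazarev, \emph{Maximal contact and symplectic structures}, arXiv:1810.11728.

\bibitem{LP} A. Loi, R. Piergallini, \emph{Compact Stein surfaces with boundary as branched covers of $B^4$}, Invent. Math. 143 (2001), 325--348.

\bibitem{MS} J. Mostovoy, T. Stanford, \emph{On a map from pure braids to knots}, arXiv:math/9907088.

\bibitem{On} S. C. Onaran, \emph{Invariants of Legendrian knots from open book decompositions}, arXiv:0905.2238.

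\bibitem{Pl} O. Plamenevskaya, \emph{Contact structures with distinct Heegaard Floer invariants}, Math. Res. Lett. 11 (2004), 547--561.

\bibitem{Ro} D. Rolfsen, \emph{Knots and links}, Publish or Perish, 1976.

\bibitem{Wa} C. T. C. Wall, \emph{Diffeomorphisms of 4--manifolds}, J. London Math. Soc. 39 (1964), 131--140.

\end{thebibliography}

\end{document}
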